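# A characteristic finite element method that converges to weak solutions of the compressible Navier–Stokes equations for γ > 27/22

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence of a numerical method to weak solutions of the three-dimensional isentropic Navier–Stokes equations, for large data, has been known only for adiabatic exponents γ > 3. We give a fully discrete Eulerian–Lagrangian scheme that converges along subsequences for every γ > 27/22 in three dimensions and every γ > 1 in two. This includes γ = 5/3, 7/5 and 4/3. The scheme has no artificial pressure, and its time step is proportional to the mesh size. No bound on the numerical solution is assumed.

## 1. Problem and result

Let $d\in\{2,3\}$, let $\Omega\subset\mathbb R^d$ be a bounded open set, and put $Q=(0,T)\times\Omega$. We consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}S(\nabla u),\qquad u|_{\partial\Omega}=0.\tag{1}$$
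Here $p(\rho)=a\rho^\gamma$ and $S(\nabla u)=\mu(\nabla u+\nabla u^{\mathsf T})+\lambda(\operatorname{div}u)I$, with $a,\mu>0$ and $\nu:=2\mu+\lambda>0$. We also allow $\Omega$ to be a flat torus, in which case $\mathbb R^d$ and $H^1_0$ below mean $\Omega$ and $H^1$.

Put $P=p/(\gamma-1)$. The data satisfy $0\le\rho_0\not\equiv0$ and $E_0:=\int\frac12\rho_0|u_0|^2+P(\rho_0)<\infty$.

A *weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1_0)$ with the following properties.

- The momentum equation holds in $\mathcal D'([0,T)\times\Omega)$ with datum $\rho_0u_0$.
- Write $\Theta_b(s)=sb'(s)-b(s)$. For $b(s)=s$, and for every eventually constant $b\in C^1$ with $b(0)=0$, the extensions by zero satisfy
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+\Theta_b(\rho)\operatorname{div}u=0\tag{2}$$
in $\mathcal D'([0,T)\times\mathbb R^d)$ with datum $b(\rho_0)$.
- For a.e. $t$, $\int(\frac12\rho|u|^2+P(\rho))(t)+\int_0^t\!\int S(\nabla u):\nabla u\le E_0$.

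### Previous results

Karper [K] proved that a finite element method converges to a weak solution when $\gamma>3$, and noted that this restriction excludes physical applications. Kwon and Novotný [KN] treated inflow and outflow, again for $\gamma>3$. For smaller exponents I know of three kinds of result:

- convergence to dissipative measure-valued solutions, and hence to a strong solution while one exists [FL];
- convergence to weak solutions of the *stationary* problem for $\gamma>3/2$ [PS];
- convergence to weak solutions of the Navier–Stokes–Fourier system, *assuming* uniform pointwise bounds on the numerical solutions [FLSY].

Existence in three dimensions is due to Lions [L] for $\gamma\ge9/5$ and to Feireisl, Novotný and Petzeltová [FNP] for $\gamma>3/2$. Hong, Peng and Zhu [HPZ] recently reached $\gamma>4/3$ on the torus, and state an extension to smooth bounded domains. Liu and Zhang [LZ] reached $\gamma>9/8$ on $\mathbb R^3$. These constructions take several limits in succession and do not give convergence of a discretisation.

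### The scheme

Take conforming, shape-regular, quasi-uniform simplicial meshes of size $h$ of polyhedral open sets $\Omega_h\subset\Omega$. Assume that every compact subset of $\Omega$ lies in $\Omega_h$ for small $h$. Let $\tau=T/N$ and $t_n=n\tau$, where $c_0h\le\tau\le h/c_0$ for an arbitrary fixed $c_0\in(0,1)$.

Let $\varphi_i$ be the hat functions of all vertices $x_i$, and put
$$\omega_i=\int\varphi_i,\qquad \mathcal Rg=\sum_i\varphi_i\,\omega_i^{-1}\!\int g\varphi_i .$$
Let $V_h$ be the continuous piecewise affine vector fields vanishing on $\partial\Omega_h$. Discrete functions are extended by zero outside $\Omega_h$. Matrix norms are Frobenius norms. By Taylor's formula, fix $\kappa=\kappa(\gamma,d)>0$ such that
$$\det(I+A)^{1-\gamma}\le1+(\gamma-1)\left(-\operatorname{tr}A+\tfrac\kappa2|A|^2\right)\quad\text{for }|A|\le\tfrac14.\tag{3}$$

Start from $(\sigma^0,w^0)=(\rho_0,u_0)$ on $\Omega_h$. For $n=0,\dots,N-1$:

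1. **Project.** Set $\rho^n=\mathcal R\sigma^n$, $m^n=\mathcal R(\sigma^nw^n)$ and $p^n=p(\rho^n)$.
2. **Accelerate.** Let $u^n$ minimise, over $\{z\in V_h:\tau|\nabla z|\le\frac14\}$,
$$\int\left(\tfrac12\rho^n|z|^2-m^n\cdot z\right)+\tau\int\left(\tfrac12S(\nabla z):\nabla z+\tfrac{\kappa\tau}2p^n|\nabla z|^2-p^n\operatorname{div}z\right).$$
3. **Transport.** With $X_s(x)=x+su^n(x)$ and $J_s=\det\nabla X_s$, set $\sigma^{n+1}\circ X_\tau=\rho^n/J_\tau$ and $w^{n+1}\circ X_\tau=u^n$.

The constraint in step 2 keeps characteristics from crossing. For $0\le s\le2\tau$, $X_s$ is a bi-Lipschitz map of $\mathbb R^d$ that fixes the complement of $\Omega_h$, and $2^{-d}\le J_s\le2^d$. When the constraint is inactive, step 2 is a symmetric positive definite linear system.

Only nodal values are stored, since steps 3 and 1 combine to
$$\omega_i(\rho_i^{n+1},m_i^{n+1})=\int\rho^n(1,u^n)\,\varphi_i\circ X_\tau .$$
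These are integrals of polynomials over polytopes, as in [TU]. Write $(\rho_h,u_h)=(\rho^n,u^n)$ on $[t_n,t_{n+1})$.

**Theorem 1.** *Let $\gamma>27/22$ if $d=3$, and $\gamma>1$ if $d=2$. The scheme has a unique solution, conserves mass, and keeps $\rho_h\ge0$. Every sequence $h\to0$ has a subsequence along which*
$$\rho_h\to\rho\ \text{ and }\ \rho_hu_h\to\rho u\ \text{ in }L^1(Q),\qquad p(\rho_h)\to p(\rho)\ \text{ in }L^1_{\rm loc}(Q),\qquad u_h\rightharpoonup u\ \text{ in }L^2(0,T;H_0^1),$$
*where $(\rho,u)$ is a weak solution of (1).*

In particular, weak solutions exist for $\gamma>27/22$ on the three-dimensional torus and on every bounded open set. For these domains this goes below the exponent $4/3$ of [HPZ]. It does not reach the whole-space exponent $9/8$ of [LZ]. Convergence for $1<\gamma\le27/22$ in three dimensions is not proved here.

### Method

The starting point is the analysis of ELLAM schemes for porous media by Cheng, Droniou and Le [CDL]. They transport test functions along the numerical characteristics, and replace regularity and $L^\infty$ bounds by energy estimates and translation estimates along the flow. Sections 2 and 3 carry this out for (1), with the projection $\mathcal R$ supplying the diffusion.

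To exclude concentrations we use Monge–Ampère test functions, following Serre [S]. Capping the Hessian to pay for viscosity appears in [HPZ]. The new point in Section 4 is to perturb the equation $\det D^2U=1$ only slightly, so that the Hessian is large only on a very small set.

Section 6 proves Lions's effective flux identity in a way that tolerates the numerical errors. Section 7 adapts the argument of [FNP].

**Notation.** $\nabla$ and $\operatorname{div}$ act in space; $D$ and $\operatorname{Div}$ act in space-time. Integrals and norms of discrete functions are taken over $\Omega_h$. Constants in $\lesssim$ and $O(\cdot)$ may depend on the data, the mesh constants, and a compact set containing the supports of the test functions. The size $h$ is small in terms of that set. We drop the index $n$ when it is fixed.

## 2. Stability

We have $\int S(\nabla z):\nabla z\ge\min(\mu,\nu)\|\nabla z\|_2^2$. The operator $\mathcal R$ preserves positivity, constants and integrals. Hence $\rho^n\ge0$, mass is conserved, and step 2 is strictly convex; on the torus the positive mass controls constant fields. So the scheme is uniquely solvable.

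Define
$$\ell_n(z)=\int(\rho^nu^n-m^n)\cdot z+\tau\int\big(S(\nabla u^n)+\kappa\tau p^n\nabla u^n-p^nI\big):\nabla z .$$
Minimality gives $\ell_n(z)\ge\ell_n(u^n)$ for admissible $z$. The admissible set is symmetric, so
$$e_n:=-\ell_n(u^n)\ge0,\qquad|\ell_n(z)|\le4\tau e_n\|\nabla z\|_\infty\quad(z\in V_h).\tag{4}$$

The projection moves mass from $y$ to $x$ through a vertex $i$, according to the measure
$$d\pi_n(i,y,x)=\omega_i^{-1}\varphi_i(y)\sigma^n(y)\varphi_i(x)\,dy\,dx .$$
Its marginals in $y$ and $x$ are $\sigma^n$ and $\rho^n$. Given $i$, the points $x$ and $y$ are independent, and $w^n(y)$ has mean $w_i:=m^n_i/\rho_i^n$ (set to zero if $\rho_i^n=0$). Also,
$$\int z\cdot(\rho^nu^n-m^n)=\int z(x)\cdot(u^n(x)-w^n(y))\,d\pi_n.\tag{5}$$

For convex $\Psi$, Jensen's inequality shows that both terms on the right of
$$\int\big(\Psi(\sigma)-\Psi(\rho)\big)=\sum_i\int\varphi_i\big(\Psi(\sigma)-\Psi(\rho_i)\big)+\int\Big(\sum_i\varphi_i\Psi(\rho_i)-\Psi(\rho)\Big)\tag{6}$$
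are nonnegative. Let $\Lambda(s)=s\log\frac s{1+s}$. Then $-1\le\Lambda\le0$, $0\le\Theta_\Lambda\le1$ and $\Lambda''=s^{-1}(1+s)^{-2}$. Define the numerical dissipation by
$$\eta_n^2=\int|u^n(x)-w^n(y)|^2d\pi_n+\tau^2\!\int p^n|\nabla u^n|^2+e_n+\int\big((P+\Lambda)(\sigma^n)-(P+\Lambda)(\rho^n)\big).$$
Put $E^n=\int\frac12\sigma^n|w^n|^2+P(\sigma^n)$, $f^n=(\rho^n)^{\gamma/2}$ and $f_h=\rho_h^{\gamma/2}$.

**Lemma 2.** *We have*
$$E^{n+1}+\sum_{j\le n}\tau\int S(\nabla u^j):\nabla u^j\le E_0,\tag{7}$$
$$\max_n\int\big(\rho^n|u^n|^2+p^n\big)+\sum_n\tau\|u^n\|_{H^1}^2+\sum_n\eta_n^2\lesssim1,\tag{8}$$
$$\sum_i\int\varphi_i\big|\sqrt{\sigma^n}-\sqrt{\rho_i^n}\big|^2+\int|w^n(y)-w_i|^2d\pi_n+h^2\|\nabla f^n\|_2^2\lesssim\eta_n^2.\tag{9}$$
*In particular, $\sum_nh\eta_n\lesssim h^{1/2}$ and $\|\nabla f_h\|_{L^2_{t,x}}\lesssim h^{-1/2}$.*

*Proof.* Transport conserves kinetic energy. By (3),
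$$\int P(\sigma^{n+1})=\int P(\rho)J_\tau^{1-\gamma}\le\int\Big(P(\rho)-\tau p\operatorname{div}u+\tfrac{\kappa\tau^2}2p|\nabla u|^2\Big).$$
Combining this with $\ell_n(u)=-e_n$ and (5) gives
$$E^{n+1}+\tau\!\int\! S(\nabla u):\nabla u+\tfrac12\!\int\!|u(x)-w(y)|^2d\pi+\tfrac{\kappa\tau^2}2\!\int\! p|\nabla u|^2+e_n+\int\!\big(P(\sigma)-P(\rho)\big)\le E^n .$$
This proves (7), and (8) except for the $\Lambda$ term. On the torus the mean $\bar u$ is controlled by
$$|\bar u|\int\rho\le\int\rho|u|+\|\rho\|_\gamma\|u-\bar u\|_{\gamma'},$$
since $H^1\subset L^{\gamma'}$ in our range.

Because $|\partial_J(J\Lambda(\rho/J))|\le1$, we have $|\int\Lambda(\sigma^{n+1})-\int\Lambda(\rho^n)|\lesssim\tau\|\nabla u^n\|_1$. Telescoping bounds the sum of the $\Lambda$ terms.

For (9), note that $(P+\Lambda)''(s)\gtrsim1/s$ and $s\log(s/r)-s+r\ge(\sqrt s-\sqrt r)^2$. Thus the first term on the right of (6) controls the first term of (9). The second term of (9) is at most $\int|w(y)-u(x)|^2d\pi$, by conditional independence.

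By homogeneity, $P(s)-P(r)-P'(r)(s-r)\gtrsim|s^{\gamma/2}-r^{\gamma/2}|^2$. So the last term of (6) controls $\sum_i\int\varphi_i|\rho_i^{\gamma/2}-f|^2$. On a cell where the largest and smallest nodal values are $\rho_i>0$ and $\rho_j$, this sum is $\gtrsim h^d(\rho_i^{\gamma/2}-\rho_j^{\gamma/2})^2$. On that cell $\rho_i\varphi_i\le\rho\le\rho_i$. Since $\gamma-2>-1$,
$$\int_{\rm cell}\rho^{\gamma-2}|\nabla\rho|^2\lesssim h^{d-2}\rho_i^{\gamma-2}(\rho_i-\rho_j)^2\lesssim h^{d-2}(\rho_i^{\gamma/2}-\rho_j^{\gamma/2})^2 .$$
Summing over the cells completes (9). ∎

We also use the interpolants along characteristics,
$$\varrho_h(t_n+s,X_s)=\rho^n/J_s,\qquad v_h(t_n+s,X_s)=u^n\qquad(0\le s<\tau).$$
They obey the same energy bounds, and $v_h$ is bounded in $L^2H^1$.

Integrating along characteristics and changing variables gives the translation estimate of [CDL, Section 5]:
$$\|g\circ X_s-g\|_1\lesssim s\|u^n\|_2\|\nabla g\|_2\qquad(g\in H^1(\Omega_h)).$$
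For $g=u^n$ and $g=f^n$, the right side has time integral $O(h)$ and $O(h^{1/2})$ respectively. Also $J_s\to1$ in $L^1(Q)$, and the densities are bounded in $L^\gamma$. Hence
$$\varrho_h-\rho_h\to0\ \text{ and }\ v_h-u_h\to0\ \text{ in }L^1(Q),\qquad\max_n\|\tau u^n\|_\infty\to0.\tag{10}$$
The last statement holds because $\tau u^n$ is $\frac14$-Lipschitz and has $L^2$ norm $O(\tau^{1/2})$.

## 3. Consistency

Let $I_h$ be the Scott–Zhang interpolant [SZ]. For $z$ supported in a fixed compact subset of $\Omega$, we have $I_hz\in V_h$ and
$$\|\nabla I_hz\|_r\lesssim\|\nabla z\|_r\ (r=2,\infty),\quad\|z-I_hz\|_\infty\lesssim h\|\nabla z\|_\infty,\quad\|\nabla(z-I_hz)\|_2\lesssim h\|\nabla^2z\|_2 .$$

**Lemma 3.** *For such a Lipschitz field $z$,*
$$\int z\cdot(\rho^nu^n-m^n)=\tau\int p^n\operatorname{div}z-\tau\int S(\nabla u^n):\nabla I_hz+O(h\eta_n\|\nabla z\|_\infty).\tag{11}$$
*Let $W(x,\xi)$ be smooth with $|\nabla_x\nabla_\xi W|\le K$, and put $G_i=\sup_{\operatorname{supp}\varphi_i}|\nabla_xW(\cdot,w_i)|$. Then*
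$$\Big|\int\big(W(x,w^n(y))-W(y,w^n(y))\big)d\pi_n\Big|\lesssim h\eta_n\big(K+\|G_i\|_{L^2(\pi_n)}\big).\tag{12}$$

*Proof.* Apply (4) to $I_hz$. The errors in (11) are bounded by $\|\nabla z\|_\infty$ times
$$\tau e_n+\tau^2\int p|\nabla u|+h\|\rho u-m\|_1+\tau h\|\nabla p\|_1 .$$
The last term comes from integrating $p\operatorname{div}(I_hz-z)$ by parts. Each term is $O(h\eta_n)$ by Cauchy–Schwarz, (5), (8), (9) and $p=af^2$.

In (12), replacing $w(y)$ by $w_i$ costs $O(Kh\eta_n)$. Since $\int\varphi_i(\rho_i-\sigma)=0$, what remains equals
$$\sum_i\int\varphi_i(\rho_i-\sigma)\big(W(\cdot,w_i)-W(x_i,w_i)\big).$$
For any numbers $G_i\ge0$, Cauchy–Schwarz and (9) give
$$\sum_iG_i\int\varphi_i|\sigma-\rho_i|\lesssim\eta_n\Big(\sum_i\omega_i\rho_iG_i^2\Big)^{1/2}.\tag{13}$$
This proves (12). ∎

Write $\dot\psi=\partial_t\psi+v_h\cdot\nabla\psi$. Let $\mathcal B$ be the set of smooth $b$ with $b(0)=0$ and $b''\in C_c^\infty(0,\infty)$.

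**Lemma 4.** *For $b\in\mathcal B$ there are measures $\mathfrak m_h$ of total variation $\lesssim\sup|b''|/P''$, nonpositive if $b$ is convex, such that for $\psi\in C_c^\infty([0,T)\times\mathbb R^d)$,*
$$\int_Q\big(b(\varrho_h)\dot\psi-\Theta_b(\rho_h)\operatorname{div}u_h\,\psi\big)+\int_{\Omega_h}b(\rho_0)\psi(0)+\int\psi\,d\mathfrak m_h=O_b\big(h^{1/2}\|\psi\|_{W^{1,\infty}}\big).\tag{14}$$
*For $\psi\in C_c^\infty([0,T)\times\Omega)^d$,*
$$\int_Q\big(\varrho_hv_h\cdot\dot\psi+p(\rho_h)\operatorname{div}\psi-S(\nabla u_h):\nabla\psi\big)+\int\rho_0u_0\cdot\psi(0)=O\big(h^{1/2}\|D\psi\|_\infty+h\|\nabla^2\psi\|_\infty\big).\tag{15}$$
*For $\zeta\in C_c^\infty(\Omega)$, the function $t\mapsto\int\varrho_h(1,v_h)\zeta$ has variation $O(\|\zeta\|_{W^{1,\infty}})$.*

*Proof.* Within a time step,
$$\frac d{dt}\int b(\varrho_h)\psi=\int b(\varrho_h)\dot\psi-\int\Theta_b(\rho/J_s)\,\partial_sJ_s\;\psi\circ X_s .$$
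The function $\Theta_b$ is bounded, and
$$|\partial_sJ_s-\operatorname{div}u|\lesssim\tau|\nabla u|^2,\qquad|\Theta_b(\rho/J_s)-\Theta_b(\rho)|\lesssim_b\tau|\nabla u|,\qquad|X_s-x|\le\tau|u| .$$
So replacing the last integral by $\int\Theta_b(\rho)\operatorname{div}u\,\psi$ costs $O_b(\tau\|\psi\|_{W^{1,\infty}})$ in total.

The jump of $b(\varrho_h)$ at $t_n$ is
$$\big(b(\mathcal R\sigma)-\mathcal Rb(\sigma)\big)+\big(\mathcal Rb(\sigma)-b(\sigma)\big).$$
The first bracket defines $\mathfrak m_h$ on $\{t=t_n\}$, and Jensen's inequality gives its sign for convex $b$. With $C_b=\sup|b''|/P''$, both functions $C_bP\pm b$ are convex. The modulus of this bracket is therefore at most $C_b(\mathcal RP(\sigma)-P(\rho))$, whose integral is at most $C_b\eta_n^2$.

The second bracket, tested with $\psi$, equals
$$\sum_i\int\varphi_i\big(b(\sigma)-b(\rho_i)\big)\Big(\omega_i^{-1}\!\int\varphi_i\psi-\psi\Big).$$
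This is $O_b(h\eta_n\|\nabla\psi\|_\infty)$ by (13). Summing over $n$ proves (14).

Within a step we also have $\frac d{dt}\int\varrho_hv_h\cdot\psi=\int\varrho_hv_h\cdot\dot\psi$. The momentum jump at $t_n$ is $(m-\sigma w)+(\rho u-m)$. For the first part use (12) with $W=\xi\cdot\psi(t_n,x)$. In the second, replace $\psi(t_n)$ by its mean $z$ over $[t_n,t_{n+1}]$, at a cost $O(\tau\eta_n\|\partial_t\psi\|_\infty)$, and use (11). This proves (15). The same bounds on the jumps prove the last assertion. ∎

The test functions of Section 5 have very large time derivatives, so we need a sharper estimate for them. Let $\vartheta(s)=1-|s/\tau-1|$ on $[0,2\tau]$. For functions $G(t,x,\xi)$ and $G(t,x)$ respectively, define
$$\langle G\rangle=\sum_n\int_0^{2\tau}\!\!\int\vartheta(s)\,\rho^n\,G(t_n+s,X_s,u^n)\,dx\,ds,$$
$$\langle G\rangle_p=2\sum_n\int_0^{\tau}\!\!\int\vartheta(s)\,p^n\,G(t_n+s,X_s)\,dx\,ds .$$
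Write $V=(1,\xi)$.

**Lemma 5.** *Let $\Phi\in C_c^\infty(Q)$ with $|\nabla^2\Phi|\le K$, and put $Y=\langle|(V\cdot D)\nabla\Phi|^2\rangle$. Then*
$$\langle V\cdot D^2\Phi\,V\rangle+\langle\Delta\Phi\rangle_p\lesssim\|\nabla^2\Phi\|_{L^2(Q)}+h^{1/2}(K+Y^{1/2}).$$

*Proof.* Let $\psi=\nabla\Phi$, and let $Y_n$ be the $n$-th term of the sum defining $Y$. Put
$$W^n(x,\xi)=\tau^{-1}\big(\Phi(t_{n+1},x+\tau\xi)-\Phi(t_n,x)\big).$$
For small $h$, $W^0=W^N=0$. Apply $g(2\tau)-2g(\tau)+g(0)=\tau\int\vartheta g''$ along each characteristic and sum over $n$. This gives
$$\langle V\cdot D^2\Phi\,V\rangle=-\sum_n(\Xi_n'+\Xi_n''),$$
where
$$\Xi'_n=\int\big(W^n(x,u(x))-W^n(x,w(y))\big)d\pi_n,\qquad\Xi''_n=\int\big(W^n(x,w(y))-W^n(y,w(y))\big)d\pi_n .$$

*The term $\Xi_n'$.* Taylor's formula in $\xi$ and (5) give
$$\Xi'_n=\int\psi(t_{n+1},X_\tau)\cdot(\rho u-m)+O(\tau K\eta_n^2).$$
Put $g(s)=\psi(t_n+s,X_s)$ and $z=\frac2\tau\int_0^\tau\vartheta g\,ds$. Then $g(\tau)-z=\int_0^\tau\vartheta^2g'\,ds$. By (5), replacing $g(\tau)$ by $z$ costs at most $\eta_n(\tau Y_n)^{1/2}$.

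By (10), $z$ is supported in a fixed compact set. Moreover $|\nabla z|\lesssim K$ and $\sum_n\tau\|\nabla z\|_2^2\lesssim\|\nabla^2\Phi\|^2_{L^2(Q)}$. Also
$$\operatorname{div}g(s)=\Delta\Phi(t_n+s,X_s)+O(K\tau|\nabla u|).$$
Thus (11) yields
$$\sum_n\Xi_n'=\langle\Delta\Phi\rangle_p+O\big(\|\nabla^2\Phi\|_{L^2(Q)}+h^{1/2}(K+Y^{1/2})\big).$$

*The term $\Xi_n''$.* We use (12). For $x',x,y\in\operatorname{supp}\varphi_i$, write $t_*=t_n+\tau/2$, $u=u(x)$ and $w=w(y)$. Since $\psi$ is $K$-Lipschitz in space,
$$\begin{aligned}\tau|\nabla_xW^n(x',w_i)|&=|\psi(t_{n+1},x'+\tau w_i)-\psi(t_n,x')|\\&\le|\psi(t_*,y+\tfrac\tau2w)-\psi(t_n,y)|+|\psi(t_{n+1},x+\tau u)-\psi(t_*,x+\tfrac\tau2u)|\\&\quad+CK\tau(1+|u|+|w|+|w_i|).\end{aligned}$$
The first increment is along a characteristic of step $n-1$, with $s\in[\tau,3\tau/2]$. The second is along one of step $n$, with $s\in[\tau/2,\tau]$. On both intervals $\vartheta\ge\frac12$. Hence
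$$\|G_i\|_{L^2(\pi_n)}^2\lesssim\tau^{-1}(Y_{n-1}+Y_n)+K^2 .$$
By (12) and Cauchy–Schwarz, $\sum_n|\Xi_n''|\lesssim h^{1/2}(K+Y^{1/2})$. ∎

## 4. A test function that is very convex on a given set

In this section $k=d+1$. For a $k\times k$ matrix $A$, let $A'$ be its spatial block. Put $I_x=\operatorname{diag}(0,I_d)$.

We use the following result on the periodic Monge–Ampère equation [C, CE]. Let $g>0$ be periodic and Hölder continuous, with mean one. Then there is a unique periodic $\zeta\in C^2$ of mean zero such that
$$I+D^2\zeta>0,\qquad\det(I+D^2\zeta)=g .$$
It satisfies $\|\zeta\|_{C^{1,\beta}}\le C_1$, where $\beta\in(0,1)$ and $C_1$ depend only on the torus and a bound for $|\log g|$. Its $C^{2,\beta}$ norm is bounded in terms of these data and $\|g\|_{C^\beta}$.

**Lemma 6.** *There are $C,c>0$, depending only on $d$, with the following property. Let $E\subset[-1,1]^k$ be compact, let $K,\Gamma\ge C$, and suppose $\Gamma|E|\le1$. Put $\delta=\Gamma|E|+1/K$. Then there is $\Phi\in C_c^\infty((-2,2)^k)$ whose Hessian splits into symmetric measurable parts, $D^2\Phi=A+\mathsf N$, such that*
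$$A\ge0,\qquad A'\le KI,\qquad|\mathsf N|\le C,\qquad\int(\operatorname{tr}A+|\mathsf N|^2)\le C\delta .$$
*At each point of $E$, either $\operatorname{tr}A'\ge K/2$ or $\det A\ge c\Gamma$.*

*Proof.* Let $H_0=(I+I_x/K)^{-1}$. Choose a smooth function $F$, periodic for the lattice $4H_0^{-1}\mathbb Z^k$, such that $1\le F\le1+\Gamma$, $F\ge\Gamma$ on $E$, and $\int(F-1)\le\delta$ over a period cell.

*Step 1: the equation.* We seek a $4\mathbb Z^k$-periodic $\zeta$ such that $U(y)=\frac12|y|^2+\zeta(y)$ satisfies
$$M:=D^2U>0,\qquad\det M=\frac{F\circ Z}{\operatorname{mean}(F\circ Z)},\qquad Z(y):=y+K^{-1}I_xDU(y).$$
For any periodic $\zeta$, the right side is periodic and lies between $(1+\Gamma)^{-1}$ and $1+\Gamma$. Freezing it defines a map of the ball of radius $C_1$ in periodic $C^{1,\beta}$ into itself. This map is compact by the $C^{2,\beta}$ bound and continuous by uniqueness. Schauder's theorem gives a fixed point, which is smooth by elliptic regularity.

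The map $Z$ preserves time, and on each time slice it is the gradient of a uniformly convex function. So it is a diffeomorphism with Jacobian at least $1$. Hence $\operatorname{mean}(F\circ Z)\le1+\delta$, and
$$\det M\ge F\circ Z/(1+\delta).\tag{16}$$

*Step 2: capping the Hessian.* Define the spatial Moreau envelope $\tilde U$ by $\tilde U\circ Z=U+|\nabla U|^2/(2K)$. Then $D\tilde U\circ Z=DU$. So $H:=D^2\tilde U$ satisfies, at corresponding points,
$$H^{-1}=M^{-1}+I_x/K.\tag{17}$$
Thus $H>0$ and $H'\le KI$.

Let $\Phi_0(z)=\tilde U(z)-\frac12z\cdot H_0z$. Direct calculation gives $\Phi_0\circ Z=\zeta+|\nabla\zeta|^2/(2K+2)$. So $\Phi_0$ has the same periods as $F$, and $H$ has mean $H_0$. Subtract a constant so that $\Phi_0$ has mean zero.

*Step 3: the Hessian is close to the identity.* Let $\mathcal S=\{\operatorname{tr}H\ge2k\}$. On $\mathcal S$ we have $\operatorname{tr}H-k\ge\frac12\operatorname{tr}H$.

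Off $\mathcal S$, (17) gives $H\ge(1-2k/K)M$, so $\log\det H\ge-C\delta$ by (16). Apply $s-1-\log s\ge c(s-1)^2$, valid on $(0,2k)$, to the eigenvalues of $H$. This gives
$$\operatorname{tr}H-k\ge c|H-I|^2-C\delta\quad\text{off }\mathcal S .$$
The mean of $\operatorname{tr}H-k$ is nonpositive, and $|H_0-I|\le C/K$. Integrating over a period cell therefore gives
$$\int_{\mathcal S}\operatorname{tr}H+\int_{\mathcal S^c}|H-H_0|^2\le C\delta.\tag{18}$$
In particular, $\mathcal S$ has measure at most $C\delta$ in a cell.

Since $\Phi_0$ is periodic and $D^2\Phi_0\ge-I$, we have $\|\Phi_0\|_{W^{1,\infty}}\le C$. By (18),
$$\int|D\Phi_0|^2=-\int\Phi_0\operatorname{tr}(H-H_0)\le C(\delta^{1/2}\|\Phi_0\|_2+\delta).$$
Poincaré's inequality now gives $\|\Phi_0\|_{H^1}^2\le C\delta$.

*Step 4: localisation.* Fix $\chi\in C_c^\infty((-2,2)^k)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]^k$. Set
$$\Phi=\chi\Phi_0,\qquad A=\chi1_{\mathcal S}H,\qquad\mathsf N=D^2\Phi-A .$$
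Step 3 gives the stated bounds.

Consider a point of $E$. If $\operatorname{tr}H'<K/2$ there, then $I_x\le\frac K2H^{-1}$. So $H\ge M/2$ by (17), and $\det H\ge2^{-k}\Gamma/3$ by (16). Thus $H$ satisfies one of the two alternatives. For large $K$ and $\Gamma$, either alternative puts the point in $\mathcal S$, so $A=H$ there. ∎

## 5. Higher integrability

**Proposition 7.** *For some $q_1>1$, the sequences $p(\rho_h)$ and $\varrho_h(1+|v_h|^2)$ are bounded in $L^{q_1}_{\rm loc}(Q)$.*

*Proof.* Suppose $\rho_h$ is bounded in $L^s_{\rm loc}(Q)$ for some $s\in[1,2]$, as it is for $s=1$. We first show that on every compact subset of $Q$, for large $R$,
$$R^\gamma|\{\rho_h>R\}|\lesssim R^{-s/(ds+1)}+h^{1/2}.\tag{19}$$

*Step 1: the test function.* Let $Q'$ be a closed space-time cube of half-side $r$, with spatial centre $x_0$, whose fivefold enlargement lies in $Q$. Let $E$ be a compact set of points of $Q'$ at which $\varrho_h>R$ and $t$ lies in the second half of its time step. Put
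$$\alpha=R^\gamma|E|,\qquad K=R^{s/(ds+1)},\qquad B=K^{1-1/s},\qquad\Gamma=c_1R^\gamma .$$
Note that $RB=K^{d+1}$.

Cover the time interval of $Q'$ by $O(B^{1/2})$ adjacent intervals of half-length $rB^{-1/2}$, with centres $t^j$. Let
$$\Sigma_j(t,x)=r^{-1}\big(B^{1/2}(t-t^j),\,x-x_0\big),\qquad E_j=\Sigma_j(E)\cap[-1,1]^{d+1}.$$
Each time slice of $E$ has measure $O(R^{-\gamma})$. So $\Gamma|E_j|\le1$ for a small fixed $c_1$.

Apply Lemma 6 to each $E_j$ and set $\Phi=\sum_j\Phi_j\circ\Sigma_j$. The supports have bounded overlap. Hence $D^2\Phi=A+\mathsf N$, where $A\ge0$, $|A'|\lesssim K$, and
$$|\zeta\cdot\mathsf N\tilde\zeta|\le\mathfrak n\,|\zeta|_B|\tilde\zeta|_B,\qquad|\zeta|_B^2:=B\zeta_0^2+\zeta_1^2+\dots+\zeta_d^2 .$$
Here $\mathfrak n$ is a function supported with the $\Phi_j\circ\Sigma_j$, and
$$0\le\mathfrak n\lesssim1,\qquad\int(\operatorname{tr}A'+\mathfrak n^2)\lesssim\alpha+1/K .$$
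On $E$, either $\operatorname{tr}A'\gtrsim K$ or $\det A\gtrsim BR^\gamma$.

*Step 2: lower bound.* Let $\mathcal G=\langle V\cdot AV\rangle+\langle\operatorname{tr}A'\rangle_p$. Both integrands are nonnegative, and $\vartheta\ge\frac12$ on the second half of a step. So
$$\mathcal G\gtrsim\int_E\mathsf M:A,\qquad\mathsf M=R\,(1,v_h)\otimes(1,v_h)+R^\gamma I_x,\qquad\det\mathsf M=R^{1+d\gamma}.$$
In the first alternative, $\mathsf M:A\gtrsim R^\gamma K$ directly. In the second, the arithmetic–geometric mean inequality gives
$$\mathsf M:A\ge(\det\mathsf M\det A)^{1/(d+1)}\gtrsim R^\gamma(RB)^{1/(d+1)}=R^\gamma K .$$
Therefore $\mathcal G\gtrsim K\alpha$.

*Step 3: upper bound.* Use (8), (10), the local $L^s$ bound and $s'\ge2$. The contribution of $\mathsf N$ to the left side of Lemma 5 is then bounded in modulus by a constant times
$$\langle\mathfrak n(B+|\xi|^2)\rangle+\langle\mathfrak n\rangle_p\lesssim1+B\|\mathfrak n\|_{s'}\lesssim1+B(\alpha+1/K)^{1-1/s}\lesssim(1+K\alpha)^{1/2}.$$
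Next,
$$\|\nabla^2\Phi\|_2^2\lesssim1+K\int\operatorname{tr}A'\lesssim1+K\alpha .$$
By Cauchy–Schwarz for the form $A$, the spatial part of $AV$ has squared length $\lesssim K\,V\cdot AV$. That of $\mathsf NV$ has squared length $\lesssim B+|\xi|^2$. So $Y\lesssim K\mathcal G+B$. Since $B\le K$, Lemma 5 gives
$$\mathcal G\lesssim(1+K\alpha)^{1/2}+h^{1/2}K+(hK\mathcal G)^{1/2}.$$
With Step 2 and Young's inequality, this yields $\alpha\lesssim K^{-1}+h^{1/2}$.

If $\rho^n(x)>2^dR$, then $\varrho_h>R$ along the characteristic from $x$ throughout the step. Now (10), inner regularity and a finite covering give (19).

*Step 4: removing $h$.* On cubes, Hölder's and Sobolev's inequalities and Lemma 2 give
$$\iint\rho_h^{5\gamma/3}\le\sup_t\|f_h\|_2^{4/3}\int\|f_h\|_6^2\,dt\lesssim h^{-1}.$$
So the left side of (19) is also $\lesssim h^{-1}R^{-2\gamma/3}$. Moreover $\min(h^{1/2},h^{-1}R^{-2\gamma/3})\le R^{-2\gamma/9}$. Thus a bound in $L^s_{\rm loc}$ implies a bound in $L^{\tilde s}_{\rm loc}$ for every
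$$\tilde s<\gamma+\min\Big(\frac s{ds+1},\frac{2\gamma}9\Big).$$

Let $s_*$ be the supremum of the exponents for which $\rho_h$ is locally bounded. Taking $s=1$ shows that $s_*>\gamma$. Suppose $d=3$ and $s_*\le3/2$. Since $11\gamma/9>3/2$, we must have $s_*\ge\gamma+s_*/(3s_*+1)$. Then
$$\gamma\le\frac{3s_*^2}{3s_*+1}\le\frac{27}{22},$$
a contradiction. In both dimensions, therefore, $\rho_h$ is bounded in $L^s_{\rm loc}$ for some $s>\max(\gamma,d/2)$.

*Step 5: kinetic energy.* By Sobolev's inequality there is $q_0>1$ such that, locally in space,
$$\|\rho_h|u_h|^2\|_{q_0}\lesssim\|\rho_h\|_s\|u_h\|_{H^1}^2 .$$
The right side is locally bounded in $L^{1/2}$ in time. Interpolating with the $L^\infty L^1$ bound by Hölder's inequality bounds $\rho_h|u_h|^2$ in $L^{q_1}_{\rm loc}(Q)$, for $q_1>1$ close to $1$. By (10) and a change of variables, the same holds for $\varrho_h|v_h|^2$. ∎

## 6. The effective viscous flux

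Pass to a subsequence with $\rho_h,\varrho_h\rightharpoonup\rho$ and $u_h,v_h\rightharpoonup u$. Bars denote weak limits along further subsequences; only countably many are needed. We may assume $q_1\le2$, and we fix $1<q<q_1$.

### The velocity

Let $a_h$ be a component of $\varrho_h(1,v_h)$. Let $g_h$ be bounded in $L^\infty$, with $\nabla g_h$ bounded in $L^2$. Then $\overline{ag}=\bar a\,\bar g$, by the following standard argument [L].

Test with $\theta(t)\zeta(x)$, and mollify $g_h$ in space at a fixed small scale. The error is uniformly small, because $a_h$ is bounded in $L^{2\gamma/(\gamma+1)}$. Then move the mollifier onto $\zeta a_h$. By Lemma 4 the result is bounded in $BV$, hence strongly precompact in $L^1$, and the claim follows.

Apply this to $g_h=[v_h]_L$, where $[\xi]_L=\xi\min(1,L/|\xi|)$. Letting $L\to\infty$ and using Proposition 7 gives
$$\overline{\varrho v}=\rho u,\qquad\overline{\varrho|v|^2}=\overline{\varrho v}\cdot u=\rho|u|^2 .$$
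Expanding the square, we obtain for every $Q'\Subset Q$
$$\lim_{L\to\infty}\lim_{h\to0}\int_{Q'}\varrho_h\big|v_h-[u]_L\big|^2=0.\tag{20}$$
Hence $\varrho_hv_h\otimes v_h\rightharpoonup\rho u\otimes u$ locally. For bounded $b\in\mathcal B$ we have $|b(s)|\lesssim_b\min(s,1)$, so (10) and (20) also give
$$b(\varrho_h)(1,v_h)-b(\rho_h)(1,u)\to0\quad\text{in }L^1(Q).\tag{21}$$

### Compact divergences

Call a sequence of distributions *tame* if, for every open $Q'\Subset Q$, it is totally bounded in the seminorm dual to $\{\psi\in C_c^\infty(Q'):\|D\psi\|_\infty\le1\}$. Using this topology together with Lipschitz truncation is an idea of [CDM].

Bounded sequences of measures are tame, by Arzelà–Ascoli. Also, $\operatorname{Div}\mathbf V_h$ is tame if $\mathbf V_h$ can be approximated arbitrarily well, in $\limsup_h\|\cdot\|_{L^1(Q')}$, by sequences with tame divergence.

**Lemma 8.** *Let $\mathbf V_h$ be bounded in $L^r_{\rm loc}$, $1<r<\infty$, with tame divergence. Then for every $g\in L^\infty(Q)$, the sequence $\operatorname{Div}(g\mathbf V_h)$ is tame. It is also precompact in $W^{-1,\tilde r}_{\rm loc}$ for $1<\tilde r<r$.*

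*Proof.* For smooth $g$, tameness follows from the product rule. For general $g$, approximate it by smooth functions in $L^{r'}$.

For precompactness we may take $g$ compactly supported. Given $\|\psi\|_{W^{1,\tilde r'}}\le1$ and $L>1$, Lipschitz truncation provides $\psi_L$ with
$$\|\psi_L\|_{W^{1,\infty}}\lesssim L,\qquad\|\psi_L\|_{W^{1,\tilde r'}}\lesssim1,\qquad|\{\psi_L\ne\psi\}|\lesssim L^{-\tilde r'}.$$
Thus $\|D(\psi-\psi_L)\|_{r'}\lesssim L^{1-\tilde r'/r'}$. Along a subsequence that is Cauchy in the seminorms,
$$\|\operatorname{Div}(g\mathbf V_h-g\mathbf V_{h'})\|_{W^{-1,\tilde r}}\lesssim L\,o(1)+L^{1-\tilde r'/r'} .$$
Let $h,h'\to0$ and then $L\to\infty$. ∎

**Proposition 9.** *For bounded $b\in\mathcal B$, a.e. in $Q$,*
$$\overline{p\,b}-\bar p\,\bar b=\nu\big(\overline{b\operatorname{div}u}-\bar b\operatorname{div}u\big).\tag{22}$$

*Proof. Step 1: the inertial term is compact.* By (14) with $b(s)=s$, $\operatorname{Div}(\varrho_h(1,v_h))$ is tame. By Lemma 8, so is each component of $\operatorname{Div}(\varrho_h[u]_L\otimes(1,v_h))$. By (20) and Cauchy–Schwarz, so is $\operatorname{Div}(\varrho_hv_h\otimes(1,v_h))$. Proposition 7 and Lemma 8 make this last sequence precompact in $W^{-1,q}_{\rm loc}$.

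*Step 2: the gradient of the flux is compact.* Let a superscript $\varepsilon$ denote spatial mollification at scale $\varepsilon=h^{3/4}$. This operation preserves precompactness in $W^{-1,q}_{\rm loc}$.

Testing (15) with $\psi^\varepsilon$ gives an error $O(h^{1/4}\|D\psi\|_\infty)$. So the mollified residual of the momentum equation is tame, and by Lemma 8 it is precompact in $W^{-1,q}_{\rm loc}$. Subtracting the inertial term shows that $\operatorname{div}S(\nabla u_h^\varepsilon)-\nabla p(\rho_h)^\varepsilon$ is precompact there too.

Fix $\chi\in C_c^\infty(Q)$. The commutators with $\chi$ are bounded in $L^q$ and compactly supported. So
$$\operatorname{div}S(\nabla(\chi u_h^\varepsilon))-\nabla(\chi p(\rho_h)^\varepsilon)$$
is precompact in $W^{-1,q}(\mathbb R\times\mathbb R^d)$. The spatial operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on this space. Applying it shows that $\nabla F_h$ is precompact there, where
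$$F_h=\chi p(\rho_h)^\varepsilon-\nu\operatorname{div}(\chi u_h^\varepsilon).$$
In other words, the space-time field $(F_h,0)$ has precompact curl in $W^{-1,q}$.

*Step 3: the div–curl lemma.* By (14) and (21), $b(\rho_h)(1,u)$ has tame divergence. By Lemma 8, so does
$$\mathbf W_h=b(\rho_h)\,\frac{(1,u)}{1+|u|}.$$
This field is bounded in $L^\infty$. A second use of Lemma 8 shows that its divergence is precompact in $W^{-1,q'}_{\rm loc}$.

The Murat–Tartar div–curl lemma [M, CDM] for the pair $L^q$, $L^{q'}$ says that $(F_h,0)\cdot\mathbf W_h$ converges in distributions to the product of the weak limits. Cancelling the positive factor $(1+|u|)^{-1}$ gives $\overline{Fb}=\bar F\,\bar b$.

*Step 4: removing the mollifier.* On open sets where $\chi=1$, we have $F_h=(p(\rho_h)-\nu\operatorname{div}u_h)^\varepsilon$. For $|y|\le\varepsilon$, Lemma 2 gives
$$\|f_h(\cdot,\cdot+y)-f_h\|_{L^2(Q')}\lesssim h^{1/4}.$$
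Now $b(\rho_h)$ is a bounded, uniformly continuous function of $f_h$. So $(\psi b(\rho_h))^\varepsilon-\psi b(\rho_h)\to0$ in $L^{q'}$ for every $\psi\in C_c^\infty(Q)$. The mollifier therefore does not affect the limit, and (22) follows. ∎

## 7. Strong convergence and proof of Theorem 1

Let $T_1$ be smooth and concave, with $T_1(s)=s$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. Put $T_k(s)=kT_1(s/k)$ and $z_k=\overline{T_k(\rho)}$. The $L^\gamma$ bound shows that $z_k\to\rho$ and $T_k(\rho)\to\rho$ in $L^1(Q)$ as $k\to\infty$.

**Oscillations are bounded.** We have the identity
$$\overline{pT_k}-\bar p\,z_k=\overline{(p(\rho_h)-p(\rho))(T_k(\rho_h)-T_k(\rho))}+(\bar p-p(\rho))(T_k(\rho)-z_k).$$
The last product is nonnegative, since $p$ is convex and $T_k$ is concave. The first term on the right is at least $a\,\overline{|T_k(\rho_h)-T_k(\rho)|^{\gamma+1}}$.

Let $o_k=\lim_h\|T_k(\rho_h)-T_k(\rho)\|_{L^{\gamma+1}(Q)}$. Lower semicontinuity gives $\|z_k-T_k(\rho)\|_{\gamma+1}\le o_k$. Integrating (22) then gives
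$$o_k^{\gamma+1}\lesssim\limsup_h\|T_k(\rho_h)-z_k\|_2\lesssim o_k .$$
Hence
$$\sup_k\Big(\limsup_h\|T_k(\rho_h)-z_k\|_{\gamma+1}+\|T_k(\rho)-z_k\|_{\gamma+1}\Big)<\infty.\tag{23}$$
Since $\gamma+1>2$, interpolation gives $T_k(\rho)-z_k\to0$ in $L^2(Q)$.

**The limit is renormalised.** Equation (2) for $b(s)=s$ follows from (14). With $b=T_k$, (14) and (21) give
$$\partial_tz_k+\operatorname{div}(z_ku)+g_k=\mathfrak m^k,\qquad g_k=\overline{\Theta_{T_k}(\rho)\operatorname{div}u}.$$
The measure $\mathfrak m^k$ has total variation $\lesssim\sup|T_k''|/P''\lesssim k^{1-\gamma}$. We include the initial datum by setting $z_k=T_k(\rho_0)$, $u=0$ and $g_k=0$ for $t<0$.

Let $b\in C^1$ be constant on $[M,\infty)$. Mollify the equation in space, apply the $BV$ chain rule in time, and use the commutator lemma [DL] for $z_k\in L^\infty$ and $u\in L^2H^1$. This shows that
$$\partial_tb(z_k)+\operatorname{div}(b(z_k)u)+\Theta_b(z_k)\operatorname{div}u+b'(z_k)g_k$$
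is a measure of total variation $O_b(k^{1-\gamma})$.

Since $|\Theta_{T_k}(s)|\le T_k(s)1_{s>k}$,
$$\|b'(z_k)g_k\|_1\lesssim_b\limsup_h\|T_k(\rho_h)1_{\rho_h>k}\|_{L^2(\{z_k\le M\})}.$$
The function on the right has $L^1$ norm $O(k^{1-\gamma})$. By (23), its norm in $L^{\gamma+1}(\{z_k\le M\})$ is bounded independently of $k$ as $h\to0$. So the right side tends to zero as $k\to\infty$, and (2) follows.

**The density converges strongly.** For $k\ge2$, put $\Theta_k=T_k-T_{1/k}$. This is a bounded nondecreasing element of $\mathcal B$. Define $L_k$ by $L_k''(s)=\Theta_k'(s)/s$ and $L_k(0)=L_k'(0)=0$. Then $L_k\in\mathcal B$ is convex and $\Theta_{L_k}=\Theta_k$. It is the sum of a linear function and an eventually constant one, so (2) applies to it.

Compare (2) with the limit of (14), using nonnegative test functions of time alone and $\mathfrak m_h\le0$. For a.e. $t$,
$$0\le\int_\Omega\big(\overline{L_k}-L_k(\rho)\big)(t)\le\int_0^t\!\!\int_\Omega\big(\Theta_k(\rho)\operatorname{div}u-\overline{\Theta_k\operatorname{div}u}\big).$$
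Both $p$ and $\Theta_k$ are nondecreasing, so (22) gives $\overline{\Theta_k\operatorname{div}u}\ge\overline{\Theta_k}\operatorname{div}u$. The right side is therefore at most
$$C\|\Theta_k(\rho)-\overline{\Theta_k}\|_2\lesssim\|T_k(\rho)-z_k\|_2+1/k\longrightarrow0 .$$

For $k\ge j$ the function $L_k-L_j$ is convex, so
$$0\le\overline{L_j}-L_j(\rho)\le\overline{L_k}-L_k(\rho).$$
Hence $\overline{L_j}=L_j(\rho)$ for every $j$. Since $L_j''=1/s$ on $[3/j,j]$, equality in Jensen's inequality for all $j$ forces the Young measure of $\rho_h$ to be a Dirac mass a.e. Thus $\rho_h\to\rho$ in $L^1(Q)$.

**Conclusion.** Proposition 7 now gives $p(\rho_h)\to p(\rho)$ in $L^1_{\rm loc}(Q)$. From (10), (20) and the $L^{2\gamma/(\gamma+1)}$ bound, both $\varrho_hv_h$ and $\rho_hu_h$ converge to $\rho u$ in $L^1(Q)$.

We can therefore pass to the limit in (15). Times near $t=0$ contribute uniformly little, by (8). This gives the momentum equation with its initial datum.

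Finally, (6) and (7) give, for $t<T-\tau$,
$$\int\tfrac12\varrho_h|v_h|^2(t)+\int P(\rho_h(t+\tau))+\int_0^t\!\!\int S(\nabla u_h):\nabla u_h\le E_0 .$$
Averaging in $t$ and using lower semicontinuity gives the energy inequality. This proves Theorem 1. ∎
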